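\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dm}{\,d\mu}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\newcommand{\AVR}{\mathrm{AVR}}

\title{Rayleigh's conjecture for compressed plates\\ and under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ball is shown to minimize the fundamental tone of a clamped plate of given volume under every uniform compression up to the buckling load of the ball, in every dimension. Between the two extreme loads, this was known only for weak compression in the plane.

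The inequality holds on all complete manifolds with nonnegative Ricci curvature and Euclidean volume growth. Rayleigh's conjecture on such manifolds, previously known in dimensions two and three, is thereby settled in all dimensions. Under a positive lower Ricci bound, spherical caps give the sharp lower bound on the buckling load for plates filling at most half the manifold, and on the fundamental tone for small plates.

The proof resembles the fixed profile strategy of Bucur and Laugesen's paired comparison, with the two nodal sets replaced by the level sets of the displacement and of a $P$-function.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Comparison theorems for clamped plates under compression}

Does the round clamped plate still have the lowest fundamental tone when it is squeezed along its edge? And does the answer survive in a curved space? We show that the ball remains optimal all the way to the load at which it buckles, in every dimension, and that flatness can be relaxed to nonnegative Ricci curvature. The usual obstacle is that the fundamental mode of a clamped plate can change sign. We get around it by studying the displacement together with an auxiliary function whose level sets do not follow the nodal set.

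Suppose $n\ge2$, and let $\Omega$ be a nonempty, relatively compact open set in $\R^n$ or in a connected, complete Riemannian $n$-manifold $M$. For $\tau\ge0$, the \emph{fundamental tone under compression $\tau$} and the \emph{buckling load} are
\[
 \Gamma(\Omega,\tau)=\inf_{u}\frac{\int_\Omega\bigl((\Delta u)^2-\tau|\nabla u|^2\bigr)}{\int_\Omega u^2},
 \qquad
 \Lambda(\Omega)=\inf_{u}\frac{\int_\Omega(\Delta u)^2}{\int_\Omega|\nabla u|^2},
\]
where $u$ ranges over the nonzero functions in $C_c^\infty(\Omega)$, or equivalently in $H^2_0(\Omega)$. Thus $\Gamma(\Omega,\tau)$ is the lowest eigenvalue of
\[
 \Delta^2u+\tau\Delta u=\Gamma u\quad\text{in }\Omega,\qquad u=|\nabla u|=0\quad\text{on }\partial\Omega .
\]
It decreases with $\tau$ and reaches zero at $\tau=\Lambda(\Omega)$.

\subsection*{Statement of results}

\begin{theorem}[Ball minimality up to the buckling load]\label{thm:flat}
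For $n\ge2$, let $\Omega\subset\R^n$ be a nonempty bounded open set and let $B$ be a ball with $|B|=|\Omega|$. Then
\begin{equation}\label{eq:main}
 \Gamma(\Omega,\tau)\ge\Gamma(B,\tau)\qquad\text{for }0\le\tau\le\Lambda(B).
\end{equation}
If equality holds for some $\tau\in[0,\Lambda(B))$, then $\Omega$ agrees with a ball up to a set of measure zero.
\end{theorem}

\begin{remark}[The extreme loads do not imply the others]
At $\tau=0$ inequality \eqref{eq:main} is Rayleigh's conjecture, and at $\tau=\Lambda(B)$ it is the P\'olya--Szeg\H{o} conjecture $\Lambda(\Omega)\ge\Lambda(B)$. These two cases only place the concave function $\Gamma(\Omega,\cdot)$ above the chord of $\Gamma(B,\cdot)$. Since $\Gamma(B,\cdot)$ is concave too, it also lies above that chord, and no comparison results. Neither case is assumed in our proof.
\end{remark}

Write $\omega_n$ for the volume of the Euclidean unit ball. The \emph{asymptotic volume ratio} of a complete noncompact manifold with $\Ric\ge0$ is $\AVR=\lim_{r\to\infty}|B_r(x)|/(\omega_nr^n)\in[0,1]$.

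\begin{theorem}[Nonnegative Ricci curvature, in every dimension]\label{thm:ricci}
For $n\ge2$, let $M$ be a complete noncompact Riemannian $n$-manifold with $\Ric\ge0$ and $\AVR>0$. Let $\Omega\subset M$ be nonempty, open and relatively compact, and let $B\subset\R^n$ be a ball of volume $|\Omega|/\AVR$. Then \eqref{eq:main} holds. In particular, if $\Omega^*\subset\R^n$ is a ball of volume $|\Omega|$ then
\[
 \Gamma(\Omega,0)\ge\AVR^{4/n}\,\Gamma(\Omega^*,0),\qquad
 \Lambda(\Omega)\ge\AVR^{2/n}\,\Lambda(\Omega^*).
\]
\end{theorem}

Krist\'aly \cite{Kristaly} proved the first of these two inequalities for $n=2,3$, and with an extra factor smaller than $1$ for $n\ge4$. Theorem~\ref{thm:ricci} removes that factor.

In positive curvature our results are partial.

\begin{theorem}[Positive Ricci curvature]\label{thm:sphere}
For $n\ge2$, let $M$ be a closed Riemannian $n$-manifold with $\Ric\ge n-1$. Let $\Omega\subset M$ be nonempty and open, and let $B$ be a cap in the unit sphere $\mathbb S^n$ with $|B|/|\mathbb S^n|=|\Omega|/|M|$.
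\begin{enumerate}
\item[(a)] If $|\Omega|\le|M|/2$ then $\Lambda(\Omega)\ge\Lambda(B)$.
\item[(b)] There is $\varepsilon_n>0$, depending only on $n$, such that if $|\Omega|\le\varepsilon_n|M|$ then $\Gamma(\Omega,0)\ge\Gamma(B,0)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Small plates versus large plates]
For $n=2,3$, the inequality in (b) is known for all volumes \cite{Kristaly}. For $n\ge4$, that paper proves it only for sufficiently \emph{large} plates, and so (b) treats the opposite regime. We have not computed $\varepsilon_n$, and we do not settle the intermediate volumes.
\end{remark}

\subsection*{Future directions}

Computations of Antunes, Buoso and Freitas \cite{ABF} indicate that the disk stays optimal for a while after its eigenvalue turns negative, and then loses optimality. Can the first half of that assertion be proved? Can Theorem~\ref{thm:sphere} be extended to all volumes? Section~\ref{sec:remarks} shows where our argument stops.

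\subsection*{Outline of the paper}

Section~\ref{sec:notation} introduces rank functions and radial profiles, in a setting that covers all three theorems. Section~\ref{sec:comparison} proves the basic comparison and reduces the theorems to an endpoint inequality. At the buckling load that inequality is trivial, and so this case is finished first, in Section~\ref{sec:buckling}. The remaining loads and the equality statement are handled in Section~\ref{sec:general}. Section~\ref{sec:remarks} discusses the limits of the method, and Section~\ref{sec:sphere} proves Theorem~\ref{thm:sphere}.

\subsection*{Paired comparison literature, and what is different here}

Talenti's two-ball method \cite{Talenti} symmetrizes separately on the sets $\{u>0\}$ and $\{u<0\}$. It led to the proofs of Rayleigh's conjecture by Nadirashvili \cite{Nadirashvili} for $n=2$ and by Ashbaugh and Benguria \cite{AB} for $n=2,3$. Ashbaugh and Laugesen \cite{AL} showed that it cannot succeed for $n\ge4$. The same method underlies Krist\'aly's curved results \cite{Kristaly} and their extension by Krist\'aly and Mondino \cite{KM} to $\mathrm{RCD}(0,N)$ spaces with $N$ near $2$ or $3$.

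The minimization problem under compression goes back to Kawohl, Levine and Velte \cite{KLV}; see also \cite[Chapter~11]{Henrot} and \cite{ABF}. The best earlier result we know for intermediate loads is due to Ashbaugh, Benguria and Mahadevan \cite{ABM}, who proved \eqref{eq:main} in the plane for sufficiently small $\tau$.

Our proof resembles the \emph{paired comparison method} of Bucur and Laugesen \cite{BL1,BL2}. They control two families of level sets by a single rearranged profile, using the Hardy--Littlewood inequality. They hold that profile fixed rather than optimizing it. The only freedom left is the way volume is shared between the two families, and an endpoint lemma shows that the trivial sharing is extremal.

Our argument has three analogous steps but a different pair. The nodal pair $(u_+,u_-)$ cannot reach the buckling load (Section~\ref{sec:remarks}), and so the theorems of \cite{BL1} are not applied directly. We pair $|u|$ instead with
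\[
 P=\tfrac12|\nabla u|^2+C(u),
\]
where $C$ is built from the fixed profile and the distribution function of $|u|$. The volume to be shared is the part of a superlevel set of $|u|$ that lies outside the equally large superlevel set of $P$.

\subsection*{Other related literature}

Rayleigh's conjecture in $\R^4$ and $\R^5$ was proved very recently by Suragan \cite{Suragan} and by Dai, Sun and Zhang \cite{DSZ1}. The latter authors also proved the buckling conjecture of P\'olya and Szeg\H{o} \cite{PS} up to dimension $47$ \cite{DSZ2}, extending a planar calibration argument for which we refer to their paper. These works compare the fourth order eigenvalue with the first Dirichlet eigenvalue of the same set. They too pass from the clamped function to an auxiliary scalar function, although our function and the use we make of it are different. For the mean deflection under small compression see \cite{ABLL}, and for plates under tension see \cite{FL}.

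Two of our tools are classical. Functions of the form $\frac12|\nabla u|^2+C(u)$ are the $P$-functions of Payne and Weinberger; see Sperb \cite{Sperb}. The treatment of a coefficient with known distribution but unknown placement, in Lemma~\ref{lem:coefficient}, is in the spirit of Alvino and Trombetti \cite{AT}.

\section{Notation and definitions}
\label{sec:notation}

For $0\le\kappa\le\pi^2/4$, put $\sn r=\sin(\sqrt\kappa\,r)/\sqrt\kappa$, with $\sn r=r$ when $\kappa=0$. On $[0,1)$ define
\[
 \cs=\sn',\qquad \tn=\frac{\sn}{\cs},\qquad A=\sn^{n-1},\qquad V(r)=\int_0^rA,\qquad \ell=\frac VA .
\]
The functions $A$ and $\tn$ are increasing, and
\begin{equation}\label{eq:Atn}
 (A\tn)'=A\,(n+\kappa\tn^2).
\end{equation}
From now on, $B$ is the ball of radius $1$ in the simply connected $n$-dimensional space of constant curvature $\kappa$.

Our \emph{standing assumptions} are these. The manifold $M$ has $\Ric\ge(n-1)\kappa$, the measure $\mu$ is a constant multiple of its volume, and $\Per$ is the same multiple of perimeter in $M$. The relatively compact open set $\Omega\ne M$ has $\mu(\Omega)=V(1)$, and
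\begin{equation}\label{eq:iso}
 \Per(D)\ge A(s)\qquad\text{whenever } D\subset\Omega \text{ and } \mu(D)=V(s).
\end{equation}

Each theorem reduces to this setting by scaling the metric. For Theorems~\ref{thm:flat} and~\ref{thm:ricci}, take $\kappa=0$, arrange $|\Omega|=\omega_n\AVR$, and let $\mu$ be volume divided by $n\omega_n\AVR$. Then \eqref{eq:iso} is Brendle's isoperimetric inequality \cite{Brendle},
\[
 |\partial D|\ge n(\omega_n\AVR)^{1/n}|D|^{1-1/n},
\]
which is the classical one in $\R^n$. For Theorem~\ref{thm:sphere}, let $R\le\pi/2$ be the radius of the cap. Divide distances by $R$, take $\kappa=R^2$, and normalize $\mu(\Omega)=V(1)$. Then \eqref{eq:iso} is the L\'evy--Gromov inequality \cite[Appendix~C]{Gromov}: $|\partial D|/|M|$ is at least the corresponding ratio for a cap with the same volume fraction in the model sphere.

\subsection*{Rank functions}

For a Lipschitz function $f\ge0$ with compact support in $\Omega$, define $s_f(t)$ by
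\[
 \mu(\{f>t\})=V(s_f(t)),\qquad t\ge0 .
\]
By Ryff's theorem \cite{Ryff}, a measurable function on a finite nonatomic measure space is the composition of its decreasing rearrangement with a measure preserving map. Hence there is a map $\rho_f:\Omega\to[0,1]$ that carries $\mu$ to $A(r)\,dr$ and satisfies
\[
 \{f>t\}=\{\rho_f<s_f(t)\}
\]
up to null sets, for each $t\ge0$. We call $\rho_f$ a \emph{rank function} of $f$.

Because $\nabla f=0$ almost everywhere on each level set of $f$, we have $\rho_f=s_f(f)$ almost everywhere on $\{\nabla f\ne0\}$. The coarea and layer cake formulas therefore read
\begin{align}
 \int k(\rho_f)\,\Psi(f)\,|\nabla f|\dm&=\int_0^\infty k(s_f(t))\,\Psi(t)\Per(\{f>t\})\,dt,\label{eq:coarea}\\
 \int k(\rho_f)\bigl(\Psi(f)-\Psi(0)\bigr)\dm&=\int_0^\infty\Psi'(t)\Bigl(\int_0^{s_f(t)}kA\Bigr)dt,\label{eq:cake}
\end{align}
for $k$ continuous on $[0,1)$ and $\Psi$ locally Lipschitz. We also use the Hardy--Littlewood inequality: if $\rho$ carries $\mu$ to $A(r)\,dr$ and $k$ is nondecreasing, then
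\begin{equation}\label{eq:HL}
 \int_Dk(\rho)\dm\ge\int_0^skA\qquad\text{whenever }\mu(D)=V(s).
\end{equation}

\subsection*{Radial profiles}

Let $\tau,\Gamma\ge0$. A \emph{profile for $(\tau,\Gamma)$} is a smooth even function $T$ on $[-1,1]$, positive on $[0,1)$ and zero at $1$, such that
\begin{equation}\label{eq:profile}
 -T''-(n+1)\frac{T'}{\tn}+n\kappa T=(\tau+W)T,
\end{equation}
where
\begin{equation}\label{eq:UW}
 U(r)=\int_r^1T\sn,\qquad W(r)=\frac{\Gamma}{A(r)T(r)\sn r}\int_0^rUA .
\end{equation}
As a radial function on $B$, $U$ is smooth and clamped. Since $\Delta U=-T'\sn-nT\cs$, equation \eqref{eq:profile} says that $(\Delta U+\tau U)'=WT\sn$. Then \eqref{eq:UW} gives $\Delta^2U+\tau\Delta U=\Gamma U$, and so
\begin{equation}\label{eq:ballupper}
 \Gamma(B,\tau)\le\Gamma .
\end{equation}

To a profile we attach the following smooth functions on $[0,1)$:
\[
 w=-\frac{T'}T,\qquad \gamma=\frac w{\tn}+\kappa,\qquad h=\frac{(Aw)'}A,\qquad H=W+w^2 .
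\]
By \eqref{eq:profile}, $w'=\tau+H-n\kappa-(n+1)w/\tn$, and hence
\begin{equation}\label{eq:h}
 h+2\gamma=H+\tau-(n-2)\kappa .
\end{equation}
Call the profile \emph{monotone} if $w/\tn$ and $W$ are nonnegative and nondecreasing. Then $w$, $\gamma$ and $H$ have these properties too.

\section{Level set comparison in all dimensions}
\label{sec:comparison}

Throughout this section we fix a monotone profile for $(\tau,\Gamma)$ and a nonzero $u\in C_c^\infty(\Omega)$. Write
\[
 g=|\nabla u|,\qquad D_t=\{|u|>t\},\qquad s(t)=s_{|u|}(t),\qquad
 Q(u)=\int\bigl((\Delta u)^2-\tau g^2\bigr)\dm .
\]
In view of \eqref{eq:ballupper}, the goal is to prove $Q(u)\ge\Gamma\int u^2\dm$.

Define an odd Lipschitz function $c$, an even function $C$, and the $P$-function, by
\[
 c(t)=\int_0^t\gamma(s(|t'|))\,dt',\qquad C(t)=\int_0^tc(t')\,dt',\qquad P=\tfrac12g^2+C(u).
\]
Since $\gamma(s(t))$ is nonincreasing in $t$,
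\begin{equation}\label{eq:clower}
 c(t)\ge t\,\gamma(s(t))\ge0,\qquad t\ge0 .
\end{equation}
Let $\rho_u$ and $\rho_P$ be rank functions of $|u|$ and $P$. The support of $u$ has measure $V(r_0)$ for some $r_0<1$, and we choose both rank functions to map it into $[0,r_0]$. All weights below are then bounded on the support of $u$.

For $D\subset\Omega$ with $\mu(D)=V(s)$, define the \emph{gap}
\[
 J_k(D)=\int_Dk(\rho_P)\dm-\int_0^skA .
\]
It is nonnegative when $k$ is nondecreasing, by \eqref{eq:HL}, and it vanishes when $D$ is a superlevel set of $P$.

\begin{lemma}[Paired comparison of $|u|$ and $P$]\label{lem:paired}
Under the assumptions above,
\[
 Q(u)\ge\int W(\rho_P)\,g^2\dm+2\int_0^\infty t\,\gamma(s(t))\,J_H(D_t)\,dt .
\]
\end{lemma}

\begin{proof}
Consider the symmetric tensor $S=\nabla^2u+c(u)\,\mathrm{Id}$. Integration by parts gives
\[
 \int c(u)\Delta u\dm=-\int\gamma(\rho_u)\,g^2\dm .
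\]
Bochner's formula gives $\int(\Delta u)^2\dm\ge\int\bigl(|\nabla^2u|^2+(n-1)\kappa g^2\bigr)\dm$. Expanding $|S|^2$, we obtain
\begin{equation}\label{eq:step1}
 \int(\Delta u)^2\dm\ge\int\Bigl(|S|^2+\bigl(2\gamma(\rho_u)+(n-1)\kappa\bigr)g^2-n\,c(u)^2\Bigr)\dm .
\end{equation}

The function $P$ was chosen so that $\nabla P=S\nabla u$. Thus $|\nabla P|\le|S|g$, and so
\[
 |S|^2\ge2w(\rho_P)|\nabla P|-w(\rho_P)^2g^2 .
\]
By \eqref{eq:coarea}, \eqref{eq:iso} and \eqref{eq:cake},
\[
 \int w(\rho_P)|\nabla P|\dm\ge\int_0^\infty(Aw)(s_P(t))\,dt=\int h(\rho_P)\,P\dm .
\]
Since $2P=g^2+2C(u)$, it follows that
\begin{equation}\label{eq:step2}
 \int|S|^2\dm\ge\int\Bigl((h-w^2)(\rho_P)\,g^2+2h(\rho_P)\,C(u)\Bigr)\dm .
\end{equation}

Insert \eqref{eq:step2} into \eqref{eq:step1}. By \eqref{eq:h}, the total coefficient of $g^2$ is
\[
 \tau+W(\rho_P)+\kappa+2\bigl(\gamma(\rho_u)-\gamma(\rho_P)\bigr).
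\]
In the last of these terms substitute $g^2=2P-2C(u)$, and use \eqref{eq:h} again. The outcome is
\begin{equation}\label{eq:step3}
\begin{split}
 Q(u)\ge\int W(\rho_P)\,g^2\dm&+4\int\bigl(\gamma(\rho_u)-\gamma(\rho_P)\bigr)P\dm\\
 &+2\int\bigl(H(\rho_P)-H(\rho_u)\bigr)C(u)\dm+\mathcal R,
\end{split}
\end{equation}
where
\[
 \mathcal R=\int\bigl(\kappa g^2+2h(\rho_u)C(u)-n\,c(u)^2\bigr)\dm .
\]

The second integral in \eqref{eq:step3} is nonnegative: apply \eqref{eq:HL} with $\rho=\rho_u$, $k=\gamma$ and $D=\{P>t\}$, and integrate in $t$. The third integral equals $\int_0^\infty c(t)J_H(D_t)\,dt$, and \eqref{eq:clower} bounds it below as required.

It remains to show $\mathcal R\ge0$. We have
\[
 g^2\ge2c(|u|)\tn(\rho_u)\,g-c(u)^2\tn(\rho_u)^2 .
\]
Use \eqref{eq:coarea} and \eqref{eq:iso} on the term containing $g$, and \eqref{eq:cake} and \eqref{eq:Atn} on the other terms of $\mathcal R$. Since $c'(t)=\gamma(s(t))$ almost everywhere, this gives
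\[
 \mathcal R\ge2\int_0^\infty c(t)\,\bigl[A\,(\kappa\tn+w-\gamma\tn)\bigr](s(t))\,dt .
\]
The bracket vanishes by the definition of $\gamma$.
\end{proof}

No flux across the nodal set appeared in this proof, because $c(0)=0$. That is why sign changes do no harm.

\subsection*{Reduction to an endpoint inequality}

Suppose now that $\Gamma>0$, so that $W>0$. We know the distribution of the coefficient $W(\rho_P)$, but not its position relative to $u$. To measure that position, put
\[
 \Phi(r)=\int_0^r\frac AW ,
\]
and define the \emph{effective radius} $\sigma$ of a set $D\subset\Omega$ by
\begin{equation}\label{eq:sigma}
 \Phi(\sigma)=\int_D\frac{d\mu}{W(\rho_P)} .
\end{equation}
If $\mu(D)=V(s)$ then $\sigma\le s$, by \eqref{eq:HL} with $k=-1/W$. Write $\sigma(t)$ for the effective radius of $D_t$.

\begin{lemma}[Energy with a displaced coefficient]\label{lem:coefficient}
If $\Gamma>0$ then
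\[
 \int W(\rho_P)\,g^2\dm\ge2\Gamma\int_0^\infty t\,\ell(\sigma(t))\Per(D_t)\,dt .
\]
\end{lemma}

\begin{proof}
Let $q=WT\sn/U$. By \eqref{eq:UW}, $Aq=\Gamma U^{-1}\int_0^rUA$. Since $U$ is decreasing and $-U'/U=q/W$, we get
\begin{equation}\label{eq:q}
 q\ge\Gamma\ell,\qquad (Aq)'=A\Bigl(\Gamma+\frac{q^2}W\Bigr).
\end{equation}

The measure $d\nu=d\mu/W(\rho_P)$ has total mass $\Phi(1)$. Let $\tilde\rho$ be a rank function of $|u|$ with respect to $\nu$. That is, $\tilde\rho$ carries $\nu$ to $(A/W)\,dr$, and $D_t=\{\tilde\rho<\sigma(t)\}$ up to null sets. Integrate the pointwise inequality
\[
 W(\rho_P)\,g^2\ge2|u|\,q(\tilde\rho)\,g-\frac{u^2q(\tilde\rho)^2}{W(\rho_P)} .
\]
The coarea formula for the first term, and the layer cake formula with respect to $\nu$ for the second, give
\begin{align*}
 \int W(\rho_P)\,g^2\dm
 &\ge\int_0^\infty2t\Bigl[q(\sigma)\Per(D_t)-\int_0^\sigma\frac{q^2A}W\Bigr]dt\\
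 &=\int_0^\infty2t\Bigl[q(\sigma)\bigl(\Per(D_t)-A(\sigma)\bigr)+\Gamma V(\sigma)\Bigr]dt ,
\end{align*}
where $\sigma=\sigma(t)$ and we used \eqref{eq:q}. Now $\Per(D_t)\ge A(s(t))\ge A(\sigma)$, and so we may replace $q$ by its lower bound $\Gamma\ell$. The lemma follows since $\ell A=V$.
\end{proof}

We have $\int u^2\dm=2\int_0^\infty tV(s(t))\,dt$. So Lemmas~\ref{lem:paired} and~\ref{lem:coefficient} yield
\begin{equation}\label{eq:goal}
 Q(u)-\Gamma\int u^2\dm\ge2\Gamma\int_0^\infty t\,\ell(\sigma(t))\bigl(\Per(D_t)-A(s(t))\bigr)\,dt\ge0,
\end{equation}
provided each set $D=D_t$, with measure $V(s)>0$ and effective radius $\sigma$, satisfies
\begin{equation}\label{eq:endpoint}
 \gamma(s)\,J_H(D)+\Gamma\,\ell(\sigma)A(s)\ge\Gamma\,V(s).
\end{equation}
The volume of $D$ is shared between $\{\rho_P<s\}$ and its complement. At the endpoint where the complement receives nothing, we have $J_H(D)=0$ and $\sigma=s$, and \eqref{eq:endpoint} is an equality. Thus \eqref{eq:endpoint} asserts that its left side is smallest at that endpoint.

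\section{Proof of Theorems~\ref{thm:flat} and~\ref{thm:ricci} at the buckling load}
\label{sec:buckling}

If $\Gamma=0$ then $W=0$, and Lemma~\ref{lem:paired} already gives $Q(u)\ge0$. Together with \eqref{eq:ballupper}, which gives $\Lambda(B)\le\tau$, this proves the following.

\begin{proposition}\label{prop:buckling}
If there is a monotone profile for $(\tau,0)$, then $\Lambda(\Omega)\ge\tau\ge\Lambda(B)$.
\end{proposition}

Take $\kappa=0$, and let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{n/2}$. For $0<a\le j_1$ and $b>0$, let $\varphi$ and $\psi$ be positive multiples of $r^{-n/2}J_{n/2}(ar)$ and $r^{-n/2}I_{n/2}(br)$. They are positive on $[0,1)$ and satisfy
\begin{equation}\label{eq:bessel}
 \varphi''+\frac{n+1}r\varphi'=-a^2\varphi,\qquad \psi''+\frac{n+1}r\psi'=b^2\psi .
\end{equation}
The product formula for Bessel functions \cite[\S15.41]{Watson} gives
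\begin{equation}\label{eq:alphabeta}
 \alpha(r):=-\frac{\varphi'}{r\varphi}=\sum_{i\ge1}\frac{2a^2}{j_i^2-a^2r^2},\qquad
 \beta(r):=\frac{\psi'}{r\psi}=\sum_{i\ge1}\frac{2b^2}{j_i^2+b^2r^2},
\end{equation}
and \eqref{eq:bessel} gives $\alpha(0)=a^2/(n+2)$ and $\beta(0)=b^2/(n+2)$.

With $a=j_1$, the function $T=\varphi$ is a profile for $(j_1^2,0)$. It is monotone because $w/r=\alpha$ is positive and increasing. Proposition~\ref{prop:buckling} gives $\Lambda(\Omega)\ge j_1^2\ge\Lambda(B)$, and the choice $\Omega=B$ shows that $\Lambda(B)=j_1^2$. This proves \eqref{eq:main} for $\tau=\Lambda(B)$.

\section{Proof of Theorems~\ref{thm:flat} and~\ref{thm:ricci} below the buckling load}
\label{sec:general}

We first find a condition on the profile that implies \eqref{eq:endpoint}. Then we construct the Euclidean profile and check the condition.

\subsection{Endpoint lemma}

Here $\kappa\in[0,\pi^2/4]$ is arbitrary. Put $L=\sup_{(0,1)}\ell'$, and note that $L=1/n$ when $\kappa=0$.

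\begin{lemma}[Endpoint minimum]\label{lem:endpoint}
Consider a monotone profile with $\Gamma>0$. Suppose that for some constant $\theta\ge1$,
\begin{equation}\label{eq:criterion}
 H'\ge\theta W'\qquad\text{and}\qquad\theta\,W(0)^2\,\frac\gamma W\ge L\,\Gamma\qquad\text{on }(0,1).
\end{equation}
Then \eqref{eq:endpoint} holds for every set $D\subset\Omega$ with $\mu(D)=V(s)$, $0<s<1$. Consequently \eqref{eq:goal} holds for all $u\in C_c^\infty(\Omega)$, and $\Gamma(\Omega,\tau)\ge\Gamma\ge\Gamma(B,\tau)$.
\end{lemma}

\begin{proof}
Let $E=\{\rho_P<s\}$. The sets $D\setminus E$ and $E\setminus D$ have the same measure $\delta$, and we may assume $\delta>0$. Let $W_+$ and $W_-$ be the nondecreasing rearrangements on $(0,\delta)$ of the restrictions of $W(\rho_P)$ to $D\setminus E$ and $E\setminus D$, respectively. Then
\[
 W(0)\le W_-\le W(s)\le W_+ .
\]
We pass from $E$ to $D$ by exchanging a volume $y\in[0,\delta]$, and follow the quantity
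\[
 Z(y)=\int_{D\cap E}\frac{d\mu}{W(\rho_P)}+\int_y^\delta\frac1{W_-}+\int_0^y\frac1{W_+}.
\]
It is nonincreasing, with $Z(0)=\Phi(s)$ and $Z(\delta)=\Phi(\sigma)$. The three domains of integration have total measure $V(s)$, and each integrand is at least $1/W_+(y)$. Hence $W_+(y)\ge V(s)/Z(y)$, and so
\[
 W_+-W_-=-Z'\,W_+W_-\ge-W(0)V(s)\frac{Z'}Z
\]
almost everywhere. Integration over $(0,\delta)$ gives
\[
 J_W(D)\ge W(0)\,V(s)\log\frac{\Phi(s)}{\Phi(\sigma)} .
\]

On $(0,s)$ we have $\Phi\le V/W(0)$ and $\Phi'\ge V'/W(s)$, which compares the logarithmic derivatives of $\Phi$ and $V$. Also $J_H\ge\theta J_W$, because $H-\theta W$ is nondecreasing. Therefore
\[
 \gamma(s)J_H(D)\ge\theta\,W(0)^2\frac{\gamma(s)}{W(s)}\,V(s)\log\frac{V(s)}{V(\sigma)}
 \ge\Gamma\,V(s)\,L\log\frac{V(s)}{V(\sigma)} .
\]
Finally $(\log\ell)'=\ell'\cdot(\log V)'\le L\,(\log V)'$, and so
\[
 L\log\frac{V(s)}{V(\sigma)}\ge\log\frac{\ell(s)}{\ell(\sigma)}\ge1-\frac{\ell(\sigma)}{\ell(s)} .
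\]
Since $V(s)/\ell(s)=A(s)$, the last two displays give \eqref{eq:endpoint}.
\end{proof}

\subsection{The Euclidean profile}

Take $\kappa=0$ and $0\le\tau<j_1^2$. For $\sqrt\tau<a<j_1$ put $b=\sqrt{a^2-\tau}$, and consider the equation
\begin{equation}\label{eq:secular}
 \alpha(1)=n+\frac{a^2}{b^2}\bigl(n+\beta(1)\bigr).
\end{equation}
As $a\uparrow j_1$, only the left side blows up. As $a\downarrow\sqrt\tau$, only the right side blows up if $\tau>0$, while the left side tends to $0$ if $\tau=0$. So a solution $a$ exists, and we fix one. Normalize $\varphi(1)=\psi(1)=1$ and set
\[
 T=\varphi-\psi,\qquad\Gamma=a^2b^2 .
\]

We claim $T$ is a profile for $(\tau,\Gamma)$. It is positive on $[0,1)$, since $\varphi$ decreases and $\psi$ increases. By \eqref{eq:bessel}, equation \eqref{eq:profile} holds with $WT=b^2\varphi+a^2\psi$. To see that this $W$ is the one in \eqref{eq:UW}, let
\[
 F=r^{1-n}(r^nWT)'=b^2(n\varphi+r\varphi')+a^2(n\psi+r\psi').
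\]
Then $F'=-\Gamma rT=\Gamma U'$ by \eqref{eq:bessel}, and $F(1)=0$ by \eqref{eq:secular}. Hence $F=\Gamma U$, which integrates to \eqref{eq:UW}.

Introduce
\[
 x=\frac\psi\varphi,\qquad x_0=x(0),\qquad p=\alpha+\beta,\qquad\eta=\frac{a^2}{a^2+b^2}\in\bigl[\tfrac12,1\bigr).
\]
Then $x'=rpx$, and $x$ increases from $x_0>0$ to $1$. Since $a\ge b$, termwise inspection of \eqref{eq:alphabeta} shows that
\begin{equation}\label{eq:p}
 p\text{ is nondecreasing},\qquad p\ge\frac{a^2+b^2}{n+2},\qquad\alpha\ge\eta p .
\end{equation}
Further,
\begin{equation}\label{eq:gammaW}
 \gamma=\alpha+\frac{px}{1-x},\qquad W=\frac{b^2+a^2x}{1-x},\qquad W'=\frac{(a^2+b^2)\,rpx}{(1-x)^2}.
\end{equation}
Thus $W'>0$ on $(0,1)$, and
\begin{equation}\label{eq:gammaprime}
 \gamma'\ge\frac{px'}{(1-x)^2}\ge\frac{W'}{n+2}.
\end{equation}
In particular the profile is monotone.

\subsection{Verifying the endpoint criterion}

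Define
\begin{equation}\label{eq:theta}
 \theta=1+\inf_{(0,1)}\frac{(w^2)'}{W'},\qquad\xi=\frac{W(0)}{b^2}\ge1 .
\end{equation}
The first inequality in \eqref{eq:criterion} holds by this choice of $\theta$. The second is the content of Lemma~\ref{lem:upper} below. The mechanism is that $\theta$ is large when $x_0$ is small, while $\xi$ is large when $x_0$ is not small. So $x_0$ never has to be estimated.

\begin{lemma}[Lower bounds for $\theta$ and $\xi$]\label{lem:lower}
We have
\[
 \theta\xi>\frac{n+2}n\qquad\text{and}\qquad\theta\xi^2\ge1+\frac{16\eta-1}{n+2}.
\]
\end{lemma}

\begin{proof}
Since $w=r\gamma$, we have $(w^2)'=2r\gamma^2+2r^2\gamma\gamma'$. From \eqref{eq:p} and \eqref{eq:gammaW},
\[
 (1-x)\gamma\ge p\,\bigl(\eta+(1-\eta)x\bigr),\qquad
 r^2\gamma\ge\eta\,r^2p\ge2\eta\int_0^rr'p(r')\,dr'=2\eta\log\frac x{x_0}.
\]
Combining these bounds with \eqref{eq:p}--\eqref{eq:gammaprime} yields
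\begin{equation}\label{eq:ratio}
 \frac{n+2}2\,\frac{(w^2)'}{W'}\ge\frac{\bigl(\eta+(1-\eta)x\bigr)^2}x+2\eta\log\frac x{x_0}.
\end{equation}

We use \eqref{eq:ratio} twice. First, $\eta+(1-\eta)x\ge(1+x)/2\ge\sqrt x$, and so
\begin{equation}\label{eq:theta1}
 \theta\ge\frac{n+4}{n+2}.
\end{equation}
Second, the right side of \eqref{eq:ratio} is at least $2\eta(1-\eta)+\eta^2/x+2\eta\log(x/x_0)$. Over all $x>0$ this expression is smallest at $x=\eta/2$. Hence
\begin{equation}\label{eq:theta2}
 (n+2)(\theta-1)\ge4\eta\Bigl(2-\eta+\log\frac\eta{2x_0}\Bigr).
\end{equation}

By \eqref{eq:gammaW}, $\xi\ge1+x_0/(1-\eta)$. So for $m=1,2$, inequality \eqref{eq:theta1} gives
\[
 (n+2)(\theta\xi^m-\theta)\ge4\eta z\ge4\eta(1+\log z),\qquad\text{where } z=\frac{m(n+4)x_0}{4\eta(1-\eta)} .
\]
When we add this to \eqref{eq:theta2}, the number $x_0$ cancels. Using also $-\log\bigl(2(1-\eta)\bigr)\ge2\eta-1$, we obtain
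\[
 (n+2)(\theta\xi^m-1)\ge4\eta\Bigl(3-\eta+\log\frac{m(n+4)}{8(1-\eta)}\Bigr)
 \ge4\eta\Bigl(2+\eta+\log\frac{m(n+4)}4\Bigr).
\]
For $m=1$ the right side is at least $5$, which exceeds $2(n+2)/n$. That is the first claim. For $m=2$ the logarithm is at least $\log3>1$, and $4\eta(3+\eta)\ge16\eta-1$. That is the second.
\end{proof}

\begin{lemma}[The criterion holds strictly]\label{lem:upper}
We have
\[
 \sup_{(0,1)}\frac{a^2\,W}{n\,b^2\gamma}<\theta\xi^2,\qquad\text{or equivalently}\qquad
 \theta\,W(0)^2\inf_{(0,1)}\frac\gamma W>\frac\Gamma n .
\]
\end{lemma}

\begin{proof}
The Bessel recurrence, and the analogue of \eqref{eq:alphabeta} for order $n/2+1$, give
\[
 \frac{a^2}{\alpha}=\frac{ar\,J_{n/2}(ar)}{J_{n/2+1}(ar)}
 =n+2-\frac{ar\,J_{n/2+2}(ar)}{J_{n/2+1}(ar)}\le n+2-\frac{a^2r^2}{n+4}.
\]
Since $W/\gamma\le(b^2+a^2x)/\alpha$ by \eqref{eq:gammaW}, it follows that
\[
 \frac{a^2\,W}{n\,b^2\gamma}\le N(r):=\frac1n\Bigl(n+2-\frac{a^2r^2}{n+4}+\frac{a^4}{b^2}\,\frac x\alpha\Bigr).
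\]
Here $x/\alpha=\psi/(\alpha\varphi)$, and $\alpha\varphi=-\varphi'/r$ is a positive multiple of $r^{-n/2-1}J_{n/2+1}(ar)$. The zeros of $J_{n/2+1}$ exceed $j_1$. So by the product formula, $1/(\alpha\varphi)$ is a power series in $r^2$ with nonnegative coefficients, convergent on $[0,1]$. The same is true of $\psi$. Therefore $N$ is a convex function of $r^2$, and it suffices to show $N<\theta\xi^2$ at $r=0$ and $r=1$.

At $r=0$, Lemma~\ref{lem:lower} gives
\[
 N(0)=\frac{n+2}n\Bigl(1+\frac{a^2x_0}{b^2}\Bigr)\le\frac{n+2}n\,\xi<\theta\xi^2 .
\]
At $r=1$, equation \eqref{eq:secular} gives $b^2\alpha(1)\ge n(a^2+b^2)$, and so
\[
 N(1)\le\frac{n+2}n+\frac{a^2}n\Bigl(\frac\eta n-\frac1{n+4}\Bigr).
\]
If the last bracket is nonpositive, the first part of Lemma~\ref{lem:lower} finishes the proof. Otherwise we use
\[
 a^2<j_1^2\le\tfrac12(n+2)(n+6),
\]
which follows by testing the Dirichlet Laplacian on the unit ball of $\R^{n+2}$ with $1-r^2$. This gives
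\[
 N(1)\le\frac{(n+2)^2}{2n(n+4)}+\eta\,\frac{(n+2)(n+6)}{2n^2}.
\]
By the second part of Lemma~\ref{lem:lower}, it is enough to show that the right side is less than $1+(16\eta-1)/(n+2)$. Both expressions are affine in $\eta$, and so we check $\eta=0$ and $\eta=1$. At $\eta=0$,
\[
 \frac{(n+2)^2}{2n(n+4)}\le\frac23<\frac34\le\frac{n+1}{n+2}.
\]
At $\eta=1$, the difference is
\[
 \frac{n+17}{n+2}-\frac{(n+2)(n^2+6n+12)}{n^2(n+4)}=\frac{11n^3+28n^2-72n-48}{n^2(n+2)(n+4)}.
\]
The numerator equals $8$ at $n=2$ and increases for $n\ge2$.
\end{proof}

Now Lemma~\ref{lem:endpoint} applies and proves \eqref{eq:main} for $0\le\tau<\Lambda(B)$, in both Theorem~\ref{thm:flat} and Theorem~\ref{thm:ricci}. The choice $\Omega=B$ shows that $\Gamma(B,\tau)=a^2b^2$. The last two inequalities of Theorem~\ref{thm:ricci} follow from the cases $\tau=0$ and $\tau=\Lambda(B)$ by scaling.

\subsection*{Equality in Theorem~\ref{thm:flat}}

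Suppose $\Omega\subset\R^n$, $0\le\tau<\Lambda(B)$ and $\Gamma(\Omega,\tau)=\Gamma$. Let $u\in H^2_0(\Omega)$ be a first eigenfunction, and take $u_i\in C_c^\infty(\Omega)$ converging to $u$ in $H^2$. The middle term of \eqref{eq:goal}, evaluated at $u_i$, tends to zero.

For all but countably many $t>0$, the sets $\{|u_i|>t\}$ converge in measure to $\{|u|>t\}$. The effective radius of a set of measure $V(s)>0$ is bounded below by a positive continuous function of $s$, independent of $i$. Indeed, the integral in \eqref{eq:sigma} is at least the integral of $1/W$ over the outermost shell of $B$ with that measure. Fatou's lemma and lower semicontinuity of perimeter now show that $\{|u|>t\}$ gives equality in the isoperimetric inequality, for almost every $t\in(0,\operatorname{ess\,sup}|u|)$.

Up to null sets these superlevel sets are nested balls, and so $\{u\ne0\}$ is a ball $B'$ up to a null set. Then $u\in H^2_0(B')$ and $|B'|\le|\Omega|$. If $|B'|<|\Omega|$, a translate of $u$ would be a first eigenfunction of $B$ vanishing on an open subset. This is impossible because eigenfunctions are real analytic. Hence $|B'|=|\Omega|$, and $\Omega=B'$ up to a null set.

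\section{Remarks --- why the nodal pair is replaced, and where the proof stops}
\label{sec:remarks}

\subsection*{The nodal pair cannot reach the buckling load}

Nodal comparison uses the clamped condition only through the facts that $u\in H^1_0(\Omega)$ and that $\Delta u$ has mean zero. Consider two disjoint disks of area $\pi/2$, and let $u$ equal the Dirichlet ground state on one disk and its negative on the other. Both facts hold, and the quotient for $\Gamma(\Omega,\tau)$ takes the value $\lambda(\lambda-\tau)$, where $\lambda\approx11.57$ is the Dirichlet eigenvalue of either disk. This value becomes negative before $\tau$ reaches the buckling load of the unit disk, which is about $14.68$. Lemma~\ref{lem:paired} escapes the example because it uses Bochner's formula and the vanishing of $P$ at the boundary, both of which need the full clamped condition.

\subsection*{Where the proof stops}

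Three signs matter. For $\tau>\Lambda(B)$ the coefficient $W$ is negative, and Lemma~\ref{lem:coefficient} fails. For caps larger than a hemisphere, $\gamma$ tends to $-\infty$ at the boundary and so is not nondecreasing. In negative curvature, the term $\kappa g^2$ in $\mathcal R$ has the wrong sign.

\section{Proof of Theorem~\ref{thm:sphere} --- positive curvature}
\label{sec:sphere}

Recall that $\kappa=R^2$, where $R\le\pi/2$ is the radius of the cap before rescaling.

\subsection*{Part (a): buckling}

Let $T$ be the positive radial first Dirichlet eigenfunction of a ball of radius $1$ in the $(n+2)$-dimensional sphere of curvature $\kappa$, so that
\[
 -T''-(n+1)\frac{T'}{\tn}=\lambda T .
\]
Then $T$ is a profile for $(\lambda+n\kappa,0)$. By Proposition~\ref{prop:buckling}, we need only show that $\zeta=w/\tn$ is nonnegative and nondecreasing.

For the hemisphere, $T=\cs$, $\lambda=(n+2)\kappa$ and $\zeta\equiv\kappa$. For smaller caps $\lambda>(n+2)\kappa$ by domain monotonicity, and so $\zeta(0)=\lambda/(n+2)>\kappa$. The equation for $T$ gives
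\[
 \zeta'=\frac Y{\tn},\qquad\text{where } Y=\lambda-(n+2)\zeta+\zeta(\zeta-\kappa)\tn^2 .
\]
Differentiating $Y$ yields
\[
 Y'+\Bigl(\frac{n+2}{\tn}-(2\zeta-\kappa)\tn\Bigr)Y=\zeta(\zeta-\kappa)\,(\tn^2)' .
\]
This linear equation has an integrating factor that is positive on $(0,1)$ and vanishes at $r=0$. Hence $Y>0$ on any interval $(0,r_1)$ on which $\zeta>\kappa$. On such an interval $\zeta$ increases, and so it can never return to $\kappa$. Thus $\zeta$ is increasing on $(0,1)$, which proves (a).

\subsection*{Part (b): small plates}

We perturb the Euclidean profile with $\tau=0$. Let $\varphi$ and $\psi$ be the even solutions of
\[
 -y''-(n+1)\frac{y'}{\tn}+n\kappa y=\pm a^2y,\qquad y(1)=1,
\]
with the plus and minus signs respectively. For $\kappa$ near $0$ and $a$ near its Euclidean value, they are analytic in $(r^2,a,\kappa)$ up to $r=1$. Consider the equation
\begin{equation}\label{eq:secularcurved}
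 (\varphi'(1)+\psi'(1))\sn1+2n\cs1=0 .
\end{equation}
At $\kappa=0$ it is \eqref{eq:secular}, and by \eqref{eq:alphabeta} its left side equals $2n-\sum_i4a^4/(j_i^4-a^4)$. This has nonzero derivative in $a$. The implicit function theorem therefore gives a continuous solution $a(\kappa)$ for small $\kappa$.

Put $T=\varphi-\psi$. Then $T/(1-r^2)$ is analytic in $(r^2,\kappa)$. It is positive on $[0,1]$ when $\kappa=0$, since then $T'(1)=-p(1)<0$, and so it stays positive for small $\kappa$. Equation \eqref{eq:profile} holds with $\tau=0$ and $WT=a^2(\varphi+\psi)$. The function $F=A^{-1}(AWT\sn)'$ satisfies $F'=-a^4T\sn$, and $F(1)=0$ by \eqref{eq:secularcurved}. Hence $F=a^4U$, and $T$ is a profile for $(0,a^4)$.

The five functions
\begin{gather*}
 f_1=(1-r^2)\frac w{\tn},\qquad f_2=(1-r^2)W,\qquad f_3=(1-r^2)^2\frac{\gamma'}r,\\
 f_4=(1-r^2)^2\frac{W'}r,\qquad f_5=(1-r^2)^3\frac{(w^2)'}r
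\end{gather*}
extend to jointly continuous functions of $r\in[0,1]$ and small $\kappa\ge0$. When $\kappa=0$ they are positive on $[0,1]$, by \eqref{eq:gammaW}, \eqref{eq:gammaprime} and the identity $f_5=2(1-r^2)f_1^2+2r^2f_1f_3$. So they remain positive for small $\kappa$, and the profile is monotone.

Define $\theta$ by \eqref{eq:theta}. Then
\[
 \frac1{\theta-1}=\max_{[0,1]}\frac{(1-r^2)f_4}{f_5},\qquad
 \inf_{(0,1)}\frac\gamma W=\min_{[0,1]}\frac{f_1+\kappa(1-r^2)}{f_2}.
\]
These quantities depend continuously on $\kappa$, as do $W(0)$, $\Gamma$ and $L$. The strict inequality of Lemma~\ref{lem:upper} thus shows that \eqref{eq:criterion} holds for all $\kappa$ below a threshold depending only on $n$. Since $\kappa\to0$ as $|\Omega|/|M|\to0$, Lemma~\ref{lem:endpoint} proves (b).

\begin{thebibliography}{99}

\bibitem{AT}
A.~Alvino and G.~Trombetti,
\emph{Sulle migliori costanti di maggiorazione per una classe di equazioni ellittiche degeneri},
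Ricerche di Matematica \textbf{27} (1978), 413--428.

\bibitem{ABF}
P.~R.~S.~Antunes, D.~Buoso and P.~Freitas,
\emph{On the behaviour of clamped plates under large compression},
arXiv:1907.05052 (2019).

\bibitem{AB}
M.~S.~Ashbaugh and R.~D.~Benguria,
\emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions},
Duke Mathematical Journal \textbf{78} (1995), 1--17.

\bibitem{ABM}
M.~S.~Ashbaugh, R.~D.~Benguria and R.~Mahadevan,
\emph{A sharp lower bound for the first eigenvalue of the vibrating clamped plate under compression},
preprint (2018).

\bibitem{ABLL}
M.~S.~Ashbaugh, D.~Bucur, R.~S.~Laugesen and R.~Leylekian,
\emph{Fourth order Saint-Venant inequalities: maximizing compliance and mean deflection among clamped plates},
Communications in Mathematical Physics \textbf{406} (2025), article~256.

\bibitem{AL}
M.~S.~Ashbaugh and R.~S.~Laugesen,
\emph{Fundamental tones and buckling loads of clamped plates},
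Annali della Scuola Normale Superiore di Pisa (4) \textbf{23} (1996), 383--402.

\bibitem{Brendle}
S.~Brendle,
\emph{Sobolev inequalities in manifolds with nonnegative curvature},
Communications on Pure and Applied Mathematics \textbf{76} (2023), 2192--2218.

\bibitem{BL1}
D.~Bucur and R.~S.~Laugesen,
\emph{Elliptic rearrangement for Poisson equations with mean-zero data},
arXiv:2610.29783 (2026).

\bibitem{BL2}
D.~Bucur and R.~S.~Laugesen,
\emph{Rayleigh's conjecture for vibrating plates: simpler planar proof and nonlinear extensions},
arXiv:2610.29840 (2026).

\bibitem{DSZ1}
G.~Dai, Y.~Sun and Y.~Zhang,
\emph{Rayleigh's conjecture for clamped plates in dimensions four and five},
arXiv:2611.29957 (2026).

\bibitem{DSZ2}
G.~Dai, Y.~Sun and Y.~Zhang,
\emph{Proof of the P\'olya--Szeg\H{o} conjecture up to dimension $47$},
arXiv:2611.15243 (2026).

\bibitem{FL}
P.~Freitas and R.~Leylekian,
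\emph{Extremal problems for clamped plates under tension},
arXiv:2507.07040 (2025).

\bibitem{Gromov}
M.~Gromov,
\emph{Metric Structures for Riemannian and Non-Riemannian Spaces},
Birkh\"auser, Boston, 1999.

\bibitem{Henrot}
A.~Henrot,
\emph{Extremum Problems for Eigenvalues of Elliptic Operators},
Birkh\"auser, Basel, 2006.

\bibitem{KLV}
B.~Kawohl, H.~A.~Levine and W.~Velte,
\emph{Buckling eigenvalues for a clamped plate embedded in an elastic medium and related questions},
SIAM Journal on Mathematical Analysis \textbf{24} (1993), 327--340.

\bibitem{Kristaly}
A.~Krist\'aly,
\emph{Lord Rayleigh's conjecture for vibrating clamped plates in positively curved spaces},
Geometric and Functional Analysis \textbf{32} (2022), 881--937.

\bibitem{KM}
A.~Krist\'aly and A.~Mondino,
\emph{Principal frequency of clamped plates on $\mathrm{RCD}(0,N)$ spaces: sharpness, rigidity and stability},
arXiv:2409.04337 (2024).

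\bibitem{Nadirashvili}
N.~S.~Nadirashvili,
\emph{Rayleigh's conjecture on the principal frequency of the clamped plate},
Archive for Rational Mechanics and Analysis \textbf{129} (1995), 1--10.

\bibitem{PS}
G.~P\'olya and G.~Szeg\H{o},
\emph{Isoperimetric Inequalities in Mathematical Physics},
Princeton University Press, Princeton, 1951.

\bibitem{Ryff}
J.~V.~Ryff,
\emph{Measure preserving transformations and rearrangements},
Journal of Mathematical Analysis and Applications \textbf{31} (1970), 449--458.

\bibitem{Sperb}
R.~P.~Sperb,
\emph{Maximum Principles and Their Applications},
Academic Press, New York, 1981.

\bibitem{Suragan}
D.~Suragan,
\emph{Rayleigh's conjecture in dimensions four and five},
arXiv:2611.11250 (2026).

\bibitem{Talenti}
G.~Talenti,
\emph{On the first eigenvalue of the clamped plate},
Annali di Matematica Pura ed Applicata (4) \textbf{129} (1981), 265--280.

\bibitem{Watson}
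G.~N.~Watson,
\emph{A Treatise on the Theory of Bessel Functions},
second edition, Cambridge University Press, Cambridge, 1944.

\end{thebibliography}
\end{document}
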